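\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\mult}{mult}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{NonvanCon}{Nonvanishing Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{setup}[thm]{Setup}

\begin{document}

\title[On Nonvanishing and ramified rational curves]{On Nonvanishing and ramified rational curves\\ on log canonical pairs}
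\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We strengthen the Nonvanishing theorem for uniruled log canonical pairs to a geometric dichotomy, valid for arbitrary real coefficients: either $K_X+\sum\delta_iD_i$ is $\R$-linearly equivalent to an effective divisor, or $X$ is covered by affine lines whose ramification defect along each $D_i$ is at least $\delta_i$. We also show that the proportions in which the various orders of contact occur can be prescribed exactly, and that the pseudoeffectivity of the associated log canonical divisor is the only obstruction.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The aim of this paper is to give a geometric form of Nonvanishing for all complex projective log canonical pairs.

\begin{NonvanCon}
If the log canonical divisor of a projective log canonical pair is pseudoeffective, then it is $\R$-linearly equivalent to an effective $\R$-divisor.
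\end{NonvanCon}

Lazi\'c and Meng \cite[Theorem 1.1]{LM} proved this for pairs on uniruled varieties of dimension $n$, provided that it holds for smooth varieties of dimension $n-1$. The case of smooth varieties has since been established in all dimensions in the preprint \cite{Ope26}, and this settles the conjecture by \cite[Theorem 1.4]{Has18}.

For a smooth variety without boundary, Nonvanishing has a stronger classical form: either there is a nonzero pluricanonical form, or the variety is covered by rational curves. The passage from the first form to the second is provided by \cite{MM86,BDPP}. On a uniruled pair, an analogous statement requires rational curves which see the boundary. We use the following ones.

Let $(X,\Delta)$ be a pair, and write $\Delta=\sum\delta_iD_i$ with distinct prime divisors $D_i$ and real numbers $0<\delta_i\leq1$. Let $X^\circ$ be the complement of the singular loci of $X$ and of $\Supp\Delta$. A nonconstant morphism $f\colon\A^1\to X^\circ$ whose image is not contained in $\Supp\Delta$ is a \emph{$\Delta$-ramified curve} if
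$$\#f^{-1}(D_i)\leq(1-\delta_i)\deg f^*D_i\quad\text{for every }i.$$
Here $f^*D_i$ is a divisor on $\A^1$, possibly zero. We say that $X$ is \emph{covered} by such curves if there is a dominant morphism $\A^1\times M\to X$, with $M$ a variety, whose restriction to each $\A^1\times\{m\}$ is $\Delta$-ramified.

Our main result replaces the pseudoeffectivity hypothesis in the theorem of Lazi\'c and Meng by the absence of these curves.

\begin{thm}\label{main}
Assume the Nonvanishing conjecture for smooth projective varieties in dimension $n-1$. Let $(X,\Delta)$ be a projective log canonical pair of dimension $n$ with $X$ uniruled. Then exactly one of the following holds:
\begin{enumerate}[\normalfont(a)]
\item $K_X+\Delta\sim_\R D$ for some $\R$-divisor $D\geq0$,
\item $X$ is covered by $\Delta$-ramified curves.
\end{enumerate}
\end{thm}

With \cite{Ope26}, the assumptions disappear.

\begin{coro}\label{all}
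Every projective log canonical pair satisfies exactly one of {\normalfont(a)} and {\normalfont(b)}.
\end{coro}

If $\Delta$ is reduced, then (b) says that $X^\circ\setminus\Delta$ is covered by affine lines. This dichotomy was conjectured by Keel and McKernan, who proved it for surfaces \cite{KMcK99}. For standard coefficients $\delta_i=1-1/m_i$, Campana conjectured the existence of curves all of whose orders of contact with $D_i$ are at least $m_i$, or divisible by $m_i$; see \cite[\S11]{Cam16}. Curves of higher genus of this kind were constructed in \cite{JLR25,LT26}, and the rational case is the subject of the recent preprints \cite{CT26a,CT26b,Xu26}. These are the closest earlier results, and we claim no novelty for Theorem \ref{main} when the coefficients are standard.

For the other coefficients allowed in \cite{LM}, a covering family of orbifold rational curves need not exist, even on $\PP^2$; see Example \ref{example}. This is why we measure ramification on average. Note that a component with coefficient less than $1/2$ disappears when $\Delta$ is rounded down to standard coefficients, whereas (b) demands an amount of ramification along it which is proportional to the degree.

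\medskip

Our second aim is to describe all possible ways in which this ramification can be distributed. A \emph{profile} is a finitely supported function $\nu\colon\Z_{>0}\to\Q_{\geq0}$ with $\sum_c\nu(c)=1$, and its \emph{defect} is
$$\delta(\nu):=\sum\nolimits_c\nu(c)\Big(1-\frac1c\Big).$$
Every rational number in $[0,1)$ is the defect of a profile. A curve $f$ \emph{has profile $\nu$ along} a divisor $D$ if
$$c\cdot\#\{t\mid\mult_tf^*D=c\}=\nu(c)\deg f^*D\quad\text{for all }c\geq1.$$
In that case $\#f^{-1}(D)=(1-\delta(\nu))\deg f^*D$.

\begin{thm}\label{main2}
Let $(X,\Delta)$ be a projective log canonical pair.
\begin{enumerate}[\normalfont(i)]
\item The divisor $K_X+\Delta$ is not pseudoeffective if and only if $X$ is covered by $\Delta$-ramified curves.
\item Suppose that these conditions hold, and that $\Delta=\lfloor\Delta\rfloor+\sum\delta(\nu_i)D_i$ for some profiles $\nu_i$, where the $D_i$ are the components of $\Delta-\lfloor\Delta\rfloor$. Then the curves can be chosen with profile $\nu_i$ along $D_i$ for every $i$.
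\item If $(X,\Delta)$ is klt, then the curves in {\normalfont(i)} and {\normalfont(ii)} can be chosen so that they extend to morphisms $f\colon\PP^1\to X^\circ$ with $f(\infty)\notin\Supp\Delta$.
\end{enumerate}
\end{thm}

Thus the existence of a covering family with given profiles depends only on their defects. Profiles supported at a single integer give Campana's curves. On log Fano pairs the curves can also be made to join two general points, see Theorem \ref{fano}.

Theorem \ref{main2} is the new content of the paper, and its proof does not use Nonvanishing. The effective divisor in Theorem \ref{main} is then supplied by \cite{LM}. The only recent result needed for Theorem \ref{main2} is the existence of a free rational curve in the smooth locus of a klt Fano variety \cite{Xu26,CT26b}.

The main construction is in Section \ref{sec:ram}. We first find a rational curve on which the ample part of the logarithmic tangent bundle remains positive when it is weighted by $\Delta$. This combines a theorem of Campana and P\u{a}un \cite{CP19} with the Grauert--M\"ulich method, which was applied to free rational curves in \cite{PRT24}. Next, a uniform position argument lets us distribute the weights unevenly among the points of contact. Finally, we compose with the Frobenius morphism and lift the resulting inseparable curve to characteristic zero, while its points of contact split in the prescribed way. The use of Frobenius to increase positivity goes back to Mori, and it is combined with lifting in \cite{JLR25}.

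\section{Preliminaries}\label{sec:prelim}

The ground field is $\C$, except in the proof of Proposition \ref{ram}. Our conventions on pairs and on the Minimal Model Program are those of \cite{KM98,Kol13}. Log canonical centres are proper subvarieties. For a morphism $f\colon\PP^1\to X$ and an $\R$-Cartier divisor $L$ we write $L\cdot f:=\deg f^*L$. A \emph{covering family} of rational curves is a dominant morphism $\PP^1\times M\to X$ with nonconstant members. The \emph{ample part} of a vector bundle on $\PP^1$ is the sum of its line bundle summands of positive degree.

An open subset of a dlt pair $(X,\Gamma)$ is \emph{large} if its complement has codimension at least $2$ and contains no log canonical centre. For instance, there is a smooth large open subset on which $\lfloor\Gamma\rfloor$ has simple normal crossings and $\Supp(\Gamma-\lfloor\Gamma\rfloor)$ is smooth and disjoint from $\lfloor\Gamma\rfloor$. A dlt pair has a small dlt $\Q$-factorialization \cite[Corollary 1.37]{Kol13}, which is an isomorphism over the smooth locus.

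\medskip

Let $U$ be a smooth quasiprojective variety, $G=\sum G_j$ a simple normal crossings divisor, and $f\colon\PP^1\to U$ a morphism whose image is not contained in $G$. There is an exact sequence
\begin{equation}\label{seq}
0\to f^*T_U({-}\log G)\to f^*T_U\to\bigoplus\nolimits_j\OO_{\PP^1}(f^*G_j)/\OO_{\PP^1}\to0,
\end{equation}
where a section $\xi$ of $f^*T_U$ is sent to the polar parts of $\xi(x_j)/x_j$, for local equations $x_j$ of $G_j$. Let $\Div$ denote the scheme of effective divisors on $\PP^1$. On global sections, the last map in \eqref{seq} is the differential of the map $f\mapsto(f^*G_j)_j$ from $\Mor(\PP^1,U)$ to $\prod_j\Div$. This holds in every characteristic. Recall also that $\Mor(\PP^1,U)$ is smooth at $f$ if $H^1(\PP^1,f^*T_U)=0$, and that the same is true over a base scheme \cite[Theorem II.1.7]{Kol96}.

\begin{defi}
Let $S$ be a simple normal crossings divisor on $U$, possibly zero. A nonconstant morphism $f\colon\PP^1\to U$ is \emph{log free} if $f^{-1}(S)\subseteq\{\infty\}$ and the bundle $E_f:=f^*T_U({-}\log S)$ is globally generated.
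\end{defi}

By \eqref{seq}, the log free curves with given orders of contact at $\infty$ form a smooth scheme with tangent spaces $H^0(\PP^1,E_f)$. Let $M$ be one of its components and $e\colon\PP^1\times M\to U$ the evaluation map. Along $\PP^1\times\{f\}$, the logarithmic differential of $e$ is the surjection
\begin{equation}\label{diff}
T_{\PP^1}({-}\log\infty)\oplus\big(H^0(\PP^1,E_f)\otimes\OO_{\PP^1}\big)\to E_f.
\end{equation}
In particular, $e$ is smooth on $\A^1\times M$. Hence for general $f\in M$ the curve $f|_{\A^1}$ avoids a given subset of codimension $2$ and is transversal to a given reduced divisor. Moreover, $f(\infty)$ is a general point of $U$ or of a stratum of $S$.

The following lemma contains the easy half of Theorem \ref{main2}(i).

\begin{lemma}\label{easy}
Let $(Y,G)$ be a projective log smooth pair with $G$ reduced. Then a general member $f$ of a covering family of rational curves satisfies
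\begin{equation}\label{count}
(K_Y+G)\cdot f\leq\#f^{-1}(G)-2.
\end{equation}
If $(X,\Delta)$ is a projective log canonical pair and $X$ is covered by $\Delta$-ramified curves, then $K_X+\Delta$ is not pseudoeffective.
\end{lemma}

\begin{proof}
After cutting and shrinking the parameter space $M$, we may assume that it is smooth, that $e\colon\PP^1\times M\to Y$ is generically finite, and that $G':=e^{-1}(G)_{\rm red}$ is \'etale over $M$. Then $K_{\PP^1\times M}+G'-e^*(K_Y+G)$ is effective, and restricting it to a general $\PP^1$ gives \eqref{count}.

For the second claim, let $\pi\colon Y\to X$ be a log resolution which is an isomorphism over $X^\circ$. Let $G$ be the sum of the exceptional prime divisors and of the strict transforms $\widetilde D_i$. A general curve of the given family extends to $f\colon\PP^1\to Y$, and $\#f^{-1}(G)\leq1+\sum(1-\delta_i)\widetilde D_i\cdot f$. By log canonicity and \eqref{count},
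$$\pi^*(K_X+\Delta)\cdot f\leq\Big(K_Y+G-\sum(1-\delta_i)\widetilde D_i\Big)\cdot f\leq-1.$$
Since $f$ moves in a covering family, the claim follows.
\end{proof}

We use the theorem of Campana and P\u{a}un in the following form.

\begin{thm}\label{CP}
Let $(Y,\Gamma)$ be a projective log smooth pair with rational coefficients in $[0,1]$ such that $K_Y+\Gamma$ is pseudoeffective. Let $\mathcal N\subseteq\Omega_Y^1(\log\lfloor\Gamma\rfloor)$ be a saturated subsheaf. Let $\Gamma_{\mathcal N}$ be the part of $\Gamma-\lfloor\Gamma\rfloor$ supported on those components whose conormal line at a general point lies in the fibre of $\mathcal N$. Then for every movable curve class $\alpha$ we have
$$\big(c_1(\mathcal N)+\Gamma_{\mathcal N}\big)\cdot\alpha\leq(K_Y+\Gamma)\cdot\alpha.$$
\end{thm}

\begin{proof}
Let $\pi$ be a Kawamata cover adapted to $\Gamma$. The orbifold cotangent bundle $\pi^*\Omega^1(Y,\Gamma)$ has determinant $\pi^*(K_Y+\Gamma)$. By \cite[Theorem 1.3]{CP19}, all its quotients have nonnegative degree on $\pi^*\alpha$. Over a general point of a component $\{x=0\}$ of $\Gamma_{\mathcal N}$ with coefficient $\gamma$, this bundle is generated by $\pi^*\Omega^1_Y$ and $x^{-\gamma}dx$. There $\mathcal N$ has a section $dx+x\omega$, whose pullback is divisible by $x^\gamma$ in $\pi^*\Omega^1(Y,\Gamma)$. Thus the first Chern class of the saturation of $\pi^*\mathcal N$ exceeds $\pi^*(c_1(\mathcal N)+\Gamma_{\mathcal N})$ by an effective divisor, and the result follows.
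\end{proof}

The next result is \cite[Theorem 1.1 and its corollary]{Xu26}; see also \cite[Corollary 6.2]{CT26b}.

\begin{thm}\label{Xu}
The smooth locus of a klt Fano variety of positive dimension contains a very free rational curve.
\end{thm}

We need a logarithmic consequence of it. The idea of deforming a curve out of the boundary is taken from \cite{KMcK99}.

\begin{lemma}\label{mfs}
Let $(X,S)$ be a projective $\Q$-factorial dlt pair with $S$ reduced, let $g\colon X\to T$ be a $(K_X+S)$-Mori fibre space, and let $U$ be a large open subset on which $(X,S)$ is log smooth. Then $U$ contains a log free curve contracted by $g$.
\end{lemma}

\begin{proof}
\emph{Step 1.}
Write $S=\sum S_j$, pick $m>0$ such that all $mS_j$ are Cartier, and let $\mathcal X$ be the normalisation of the stack of $m$-th roots of these Cartier divisors. It is a Deligne--Mumford stack with coarse space $X$, the map $\mathcal X\to X$ is an isomorphism over the smooth locus, and each $S_j$ pulls back to a reduced Cartier divisor $\mathcal S_j$. The pair $(\mathcal X,\sum\mathcal S_j)$ is dlt, as it is crepant over $(X,S)$ and agrees with it at the generic points of the log canonical centres.

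Among $X$ and the log canonical centres, let $W$ be minimal such that $g(W)=T$ and $\dim W>\dim T$. Say $W$ is a component of $S_1\cap\dots\cap S_k$, where $k\geq0$ is its codimension. Let $\mathcal W$ be the corresponding component of the scheme-theoretic intersection $\mathcal S_1\cap\dots\cap\mathcal S_k$, and set $\mathcal B:=\sum_{j>k}\mathcal S_j|_{\mathcal W}$. By repeated adjunction to Cartier divisors, $\mathcal W$ is normal and $(\mathcal W,\mathcal B)$ is dlt, with no further contribution to the different. Let $\mathcal G$ be a connected component of a general fibre of $\mathcal W\to T$. It has trivial generic stabiliser, and ${-}(K_{\mathcal G}+\mathcal B|_{\mathcal G})$ is ample. Since $\mathcal G$ is locally a complete intersection in $\mathcal W$ and in $\mathcal X$, both are smooth along $\mathcal G_{\rm reg}$.

\medskip

\emph{Step 2.}
We construct a nonconstant morphism $h\colon\PP^1\to\mathcal G_{\rm reg}$ such that $h^{-1}(\mathcal B)\subseteq\{\infty\}$ and $h^*T_{\mathcal G}({-}\log\mathcal B)$ is globally generated.

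If $\mathcal B$ meets $\mathcal G$, then $\dim\mathcal G=1$ by the minimality of $W$. The points of $\mathcal B\cap\mathcal G$ are general points of log canonical centres, so they have trivial stabilisers. By ampleness, $\mathcal G$ is rational, with one point on $\mathcal B$ and at most one orbifold point. A suitable map $t\mapsto t^a$ then gives $h$.

Otherwise, let $G$ be the coarse space of $\mathcal G$ and $B_G$ the branch divisor. Then $(G,B_G)$ is klt and $L:={-}(K_G+B_G)$ is ample. Consider
$$Z:=\operatorname{Proj}\Big(\bigoplus\nolimits_{a\geq0}H^0(G,\lfloor aL\rfloor)\Big)[y],\qquad\deg y=1.$$
For sufficiently divisible $\ell$, the quotient $Z/\mu_\ell$ is the projective cone over $(G,\ell L)$. The branch divisor of the quotient map is the sum of the cone over $B_G$ and of $1-1/\ell$ times the section at infinity. With this boundary the cone is a klt log Fano pair, see \cite[\S3.1]{Kol13}, so $Z$ is a klt Fano variety. Outside subsets of codimension $2$, the variety $Z$ is the total space of the line bundle ${-}K_{\mathcal G}$ on $\mathcal G_{\rm reg}$, because the stabilisers in codimension $1$ act faithfully on this line bundle. By Theorem \ref{Xu} and \cite[Proposition II.3.7]{Kol96}, this total space contains a free rational curve. Its projection is the required map $h$.

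\medskip

\emph{Step 3.}
Set $e_j:=\mathcal S_j\cdot h$. Then $e_j\geq0$, since effective divisors are nef over $T$. The bundle $V:=h^*T_{\mathcal W}({-}\log\mathcal B)$ is globally generated, being an extension of a trivial bundle by the bundle in Step 2. It is the kernel of the surjection
$$h^*T_{\mathcal X}\to\bigoplus\nolimits_{j\leq k}\OO(e_j)\oplus\bigoplus\nolimits_{j>k}\OO(e_j\infty)/\OO.$$
Hence the Deligne--Mumford stack $\Mor(\PP^1,\mathcal X)$, see \cite{Ols06}, is smooth at $h$. In a chart near $h$, identify $f^*\OO(\mathcal S_j)$ with $\OO(e_j)$. Pulling back the canonical sections for $j\leq k$, and the divisors for $j>k$, defines a map from the chart to $\prod_{j\leq k}H^0(\OO(e_j))\times\prod_{j>k}\Div$. This map is smooth at $h$ since $H^1(V)=0$.

Let $\sigma_j$ be a section with divisor $e_j\infty$, and let $M$ be the preimage of $\prod_{j\leq k}\C\sigma_j\times\prod_{j>k}\{e_j\infty\}$. It is smooth at $h$, and its tangent space is an extension of $\bigoplus_{j\leq k}\C\sigma_j$ by $H^0(V)$. This space generates $h^*T_{\mathcal X}$ generically, so the curves in $M$ cover $\mathcal X$. A general $f\in M$ satisfies $f^*\mathcal S_j=e_j\infty$ for all $j$, and $f^*T_{\mathcal X}({-}\log\sum\mathcal S_j)$ is generically, hence everywhere, generated by global sections. By the remarks after \eqref{diff}, which apply equally to the smooth locus of $\mathcal X$, a general log free deformation of $f$ lies in $U$. It is contracted by $g$, as it is a deformation of $h$.
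\end{proof}

\section{Rational curves with prescribed ramification}\label{sec:ram}

In this section we carry out the main construction, in the following situation.

\begin{setup}\label{setup}
Let $(X,\Gamma)$ be a projective log canonical pair of dimension $n$ with rational coefficients such that $K_X+\Gamma$ is pseudoeffective. Set $S:=\lfloor\Gamma\rfloor$ and $B:=\Gamma-S$. Let $U\subseteq X$ be a smooth open subset on which $S$ has simple normal crossings, and on which $\Supp B$ is smooth and disjoint from $S$. Assume that $U$ contains a log free curve on which $K_X+\Gamma$ has degree zero.
\end{setup}

\begin{defi}
A \emph{weighted bundle} consists of a vector bundle $V$ on $\PP^1$, a finite set $\Sigma\subseteq\A^1$, nonzero linear forms $\lambda_z$ on the fibres $V_z$ for $z\in\Sigma$, and a function $w\colon\Sigma\to[0,1)$. For $I\subseteq\Sigma$ put $w(I):=\sum_{z\in I}w(z)$. For a subbundle $N\subseteq V^*$ put
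$$I(N):=\{z\in\Sigma\mid\lambda_z\in N_z\}\quad\text{and}\quad\deg_wN:=\deg N+w\big(I(N)\big).$$
The weighted bundle is \emph{positive} if $\deg_wN<0$ for all $N\neq0$.
\end{defi}

Let $f$ be a log free curve in $U$ which is transversal to $\Supp B$ and satisfies $f(\infty)\notin\Supp B$. Then $E_f$ is a weighted bundle as follows: $\Sigma=f^{-1}(\Supp B)$, the form $\lambda_z$ is the differential of a local equation of $\Supp B$, and the weight $\gamma(z)$ is the coefficient of $B$ at $f(z)$.

The point of the next lemma is that the bound does not depend on the degree of the curve.

\begin{lemma}\label{GM}
In Setup \ref{setup}, let $M$ be a component of the space of log free curves in $U$ on which $K_X+\Gamma$ has degree zero. Then for very general $f\in M$, every subbundle $N\subseteq E_f^*$ of rank $k$ satisfies $\deg_\gamma N\leq k(n-k)$.
\end{lemma}

\begin{proof}
Let $P(k)$ be the maximum of $\deg_\gamma N$ over the subbundles of rank $k$, for very general $f$. We have $P(0)=0$ and $P(n)=(K_X+\Gamma)\cdot f=0$. Choose $k$ which maximises $P(k)-k(n-k)$, and assume for a contradiction that this maximum is positive. Then $0<k<n$ and $P(k)>0$, and
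\begin{equation}\label{concave}
2P(k)-P(k-s)-P(k+s)\geq2s^2\quad\text{for }0<s\leq\min\{k,n-k\}.
\end{equation}
Set $\Omega:=\Omega^1_U(\log S)$. Subbundles with given rank, degree and incidence set are parametrised by countably many schemes of finite type over $M$. Hence, after replacing $M$ by a variety \'etale over it, there is a subbundle $\mathcal N\subseteq e^*\Omega$ of rank $k$ whose restriction to each curve has weighted degree $P(k)$. We may also assume that $e^{-1}(\Supp B)$ is a disjoint union of sections, along each of which the conormal line lies in $\mathcal N$ everywhere or nowhere.

\medskip

\emph{Step 1.}
Let $\mathcal T$ be the kernel of the logarithmic differential of $e$. For a local section $\xi$ of $\mathcal T$, let $\nabla_\xi$ be the derivation of $e^*\Omega$ which kills the sections pulled back from $U$. These derivations induce an $\OO$-linear map
$$\psi\colon\mathcal T\otimes\mathcal N\to e^*\Omega/\mathcal N.$$
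We claim that $\psi=0$.

Suppose not. Restrict to a very general $f$, and let $N$ be the restriction of $\mathcal N$. Since \eqref{diff} is surjective on global sections, all summands of $\mathcal T|_{\PP^1}$ have degree at least ${-}1$. So one of them gives a nonzero map $u\colon N\otimes\OO(a)\to E_f^*/N$ with $a\geq-1$.

Let $z\in I(N)$, and let $x$ be a local equation of $\Supp B$ at $f(z)$. Near $(z,f)$, the function $x\circ e$ is a reduced equation of $e^{-1}(\Supp B)$, and $\mathcal N$ has a section $dx+(x\circ e)\omega$, with $\omega$ a section of $e^*\Omega$. Its derivative along $\xi$ is $(x\circ e)\nabla_\xi\omega$. Therefore $u$ kills $\lambda_z$ in the fibre at $z$.

Let $s$ be the rank of $u$. Let $N'\subseteq N$ be given by its kernel, and let $N''/N$ be the saturation of its image. The determinant of $(N/N')\otimes\OO(a)\to N''/N$ vanishes on $I(N)\setminus I(N')$, so
$$\deg N''-\deg N\geq\deg N-\deg N'-s+\#\big(I(N)\setminus I(N')\big).$$
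Since $I(N')\subseteq I(N)\subseteq I(N'')$ and the weights lie in $[0,1)$, we obtain
$$2\deg_\gamma N\leq\deg_\gamma N'+\deg_\gamma N''+s.$$
This contradicts \eqref{concave}.

\medskip

\emph{Step 2.}
The bundle $\mathcal N$ defines a map from $\PP^1\times M$ to the Grassmann bundle of $\Omega$. By Step 1, its differential vanishes on the kernel of $de$ at a general point, so its image has dimension $n$. Let $Y$ be a smooth projective model of this image with a generically finite morphism $\rho\colon Y\to X$, such that $\rho^{-1}(U)$ maps to the Grassmann bundle. Let $S_Y$ be the closure of $\rho^{-1}(S\cap U)_{\rm red}$, and write the ramification formula as
$$K_Y+\Gamma_Y=\rho^*(K_X+\Gamma)+R,$$
where $\Gamma_Y$ and $R$ are effective without common components. We may assume that $S_Y+\Gamma_Y+R$ has simple normal crossings support. The coefficients of $\Gamma_Y$ are at most $1$ by \cite[Proposition 5.20]{KM98}, and $K_Y+\Gamma_Y$ is pseudoeffective.

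After shrinking $M$ we have $e=\rho\circ h$ for a dominant morphism $h\colon\PP^1\times M\to Y$. By \eqref{diff}, the composite
$$h^*\rho^*\Omega\to h^*\Omega_Y^1(\log S_Y)\to\Omega^1_{\PP^1\times M}\big(\log(\{\infty\}\times M)\big)$$
is injective on every fibre. Hence $\rho^*\Omega\to\Omega^1_Y(\log S_Y)$ is an isomorphism on a neighbourhood of the image of $h$. On this neighbourhood, $\rho$ is \'etale away from $S_Y$, and we have $R=0$ and $\Gamma_Y=S_Y+\rho^*B$. In particular, the movable class $\alpha$ of the curves $h|_{\PP^1\times\{f\}}$ satisfies $(K_Y+\Gamma_Y)\cdot\alpha=0$.

Extend the tautological subbundle to a saturated subsheaf $\mathcal N_Y$ of $\Omega^1_Y(\log\lfloor\Gamma_Y\rfloor)$. Then $h^*\mathcal N_Y=\mathcal N$. As $h$ is smooth on $\A^1\times M$, each component of $e^{-1}(\Supp B)$ along which the conormal line lies in $\mathcal N$ dominates a component of $(\Gamma_Y)_{\mathcal N_Y}$. By Theorem \ref{CP},
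$$P(k)\leq\big(c_1(\mathcal N_Y)+(\Gamma_Y)_{\mathcal N_Y}\big)\cdot\alpha\leq0,$$
a contradiction.
\end{proof}

After a general base change, only the averages of the weights matter.

\begin{lemma}\label{average}
Let $(A,\Sigma,\lambda,w)$ be a positive weighted bundle, and let $\varphi\colon\PP^1\to\PP^1$ be a general polynomial of degree $d\geq2$. Let $w'\colon\varphi^{-1}(\Sigma)\to[0,1)$ be any function whose average on $\varphi^{-1}(z)$ is $w(z)$ for every $z\in\Sigma$. Then $\varphi^*A$, with the pulled back linear forms and the weights $w'$, is positive.
\end{lemma}

\begin{proof}
\emph{Step 1.}
We first restate positivity for any weighted bundle with $A$ ample. Each $z\in\Sigma$ defines the linear form $s\mapsto\lambda_z(s(z))$ on $H^0(A({-}\infty))$. Let $r(I)$ be the dimension of the span of the forms indexed by $I\subseteq\Sigma$. We claim that positivity is equivalent to
\begin{equation}\label{rank}
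w(I)<r(I)\quad\text{for all nonempty }I\subseteq\Sigma.
\end{equation}

For a subbundle $N\subseteq A^*$, the forms indexed by $I(N)$ factor through $H^0(N^*({-}\infty))$, so $r(I(N))\leq-\deg N$. Thus \eqref{rank} gives $\deg_wN<0$ when $I(N)\neq\emptyset$. When $I(N)=\emptyset$ and $N\neq0$, this follows from ampleness.

Conversely, given $I\neq\emptyset$, let $A_I\subseteq A$ be the common kernel of the $\lambda_z$ with $z\in I$, and let $A_I^+$ be its ample part. Then
\begin{equation}\label{rank2}
r(I)=\deg A-\deg A_I^+.
\end{equation}
Let $N\subseteq A^*$ be the annihilator of $A_I^+$. The colength of $A_I^+$ in its saturation in $A$ is $\#(I\setminus I(N))$, so $r(I)=-\deg N+\#(I\setminus I(N))$. If $N\neq0$, positivity shows that this exceeds $w(I)$. If $N=0$, it equals $\#I>w(I)$. This proves the claim.

\medskip

\emph{Step 2.}
Let $r'$ be the rank function of $\varphi^*A$. By \eqref{rank2} we have $r'(\varphi^{-1}(I))=d\,r(I)$.

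As $\varphi$ varies among the polynomials unramified over $\Sigma$, the monodromy group of $\varphi^{-1}(\Sigma)$ is the product of the symmetric groups of the fibres. Indeed, it surjects onto each factor, and moving a simple critical value around one point $z\in\Sigma$ gives a transposition in that fibre alone. Thus the space of polynomials together with orderings of these fibres is irreducible. The rank of each subset is constant on a dense open part of this space. Hence, for general $\varphi$, the function $r'$ is invariant under all permutations which preserve the fibres.

Suppose that \eqref{rank} fails for $w'$ and $r'$. Choose $J\subseteq\varphi^{-1}(\Sigma)$ which maximises $w'(J)-r'(J)$ and has the largest cardinality among such sets. Then $J\neq\emptyset$ and $w'(J)\geq r'(J)$. Every point whose form lies in the span of $J$ belongs to $J$. Moreover, the form of each $y\in J$ lies in the span of $J\setminus\{y\}$, since otherwise removing $y$ would increase $w'-r'$ by $1-w'(y)>0$.

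If some $y'\notin J$ were in the same fibre as $y\in J$, then transposing $y$ and $y'$ would show that the form of $y'$ lies in the span of $J\setminus\{y\}$, which is impossible. So $J=\varphi^{-1}(I)$ for some $I\neq\emptyset$, and $w'(J)=d\,w(I)<d\,r(I)=r'(J)$, a contradiction.
\end{proof}

\begin{prop}\label{ram}
In Setup \ref{setup}, let $D_1,\dots,D_r$ be distinct components of $B$, with coefficients $\gamma_1,\dots,\gamma_r$. For each $i$, let $\nu_i$ be a profile such that $\delta(\nu_i)<\gamma_i$ and such that the integers in its support have greatest common divisor $1$.

Then there is a covering family of curves $f\colon\PP^1\to U$ with $f^{-1}(S)\subseteq\{\infty\}$ and $f(\infty)\notin\bigcup D_i$, which have profile $\nu_i$ along $D_i$ for every $i$. If the curve in Setup \ref{setup} can be chosen with $E_f$ ample, then the family can be chosen to join two general points of $X$.
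\end{prop}

\begin{proof}
Set $D:=\sum D_i$, and let $m$ be a common multiple of all integers in the supports of the $\nu_i$.

\medskip

\emph{Step 1.}
In this step we find a curve which carries a positive weighted bundle.

Fix $0<\varepsilon<1$ with $\delta(\nu_i)\leq(1-\varepsilon)\gamma_i$ for all $i$, and an integer $d>n^2/\varepsilon$. Among the log free curves in $U$ on which $K_X+\Gamma$ has degree zero, choose $f_0$ such that the number $b$ of trivial summands of $E_{f_0}$ is minimal. Let $f$ be a very general log free deformation of $t\mapsto f_0(t^d)$.

By semicontinuity and the minimality of $b$, the number of trivial summands is constant near $f_0(t^d)$. So the ample parts form a family of vector bundles there. By semicontinuity again, $E_f=A\oplus\OO^{\oplus b}$, where all summands of $A$ have degree at least $d$.

Set $\Sigma:=f^{-1}(D)\subseteq\A^1$. The differential $T_{\PP^1}({-}\log\infty)\to E_f$ takes values in $A$, and $f$ is transversal to $D$, so the forms $\lambda_z$ are nonzero on $A$. Put $w(z):=\delta(\nu_i)$ if $f(z)\in D_i$. Let $N\subseteq A^*$ be a nonzero subbundle and $\widetilde N\subseteq E_f^*$ its preimage, which has the same degree. By Lemma \ref{GM},
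$$\deg_wN\leq(1-\varepsilon)\deg_\gamma\widetilde N+\varepsilon\deg N\leq n^2-\varepsilon d<0.$$
Thus $A$ is positive. If $\Sigma=\emptyset$, the deformations of $f$ prove the proposition, so assume that $\Sigma\neq\emptyset$.

Compose $f$ with a general polynomial of sufficiently divisible degree $d'$. In each fibre over $f^{-1}(D_i)$, give the label $c$ to exactly $d'\nu_i(c)$ points. By Lemma \ref{average}, after renaming we may assume the following:

\medskip

\emph{Assumption.}
The curve $f$ is log free and transversal to $D$, and $E_f=A\oplus\OO^{\oplus b}$. The points $z\in\Sigma$ carry labels $c(z)$ such that:
\begin{enumerate}
\item[(a)] the number of points of $\Sigma_i:=f^{-1}(D_i)$ with label $c$ is $\nu_i(c)\,\#\Sigma_i$, and it is divisible by $m$,
\item[(b)] the bundle $A$ is positive for the weights $w(z):=1-1/c(z)$.
\end{enumerate}

\medskip

\emph{Step 2.}
Let $\pi\colon C\to\PP^1$ be the smooth cyclic cover given by $y^m=\prod_{z\in\Sigma}(t-z)$. Write $x$ for a local equation of $D$. Let $\widetilde A\subseteq\pi^*A$ be the sheaf of sections $\xi$ such that $\xi(x)$ vanishes to order at least $mw(z)$ at the point above $z$, for each $z\in\Sigma$.

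For a subbundle $N\subseteq A^*$, the colength of $\pi^*N$ in its saturation in $\widetilde A^*$ at the point above $z$ is $mw(z)$ if $z\in I(N)$, and is zero otherwise. So the saturation has degree $m\deg_wN$. The maximal destabilising subbundle of $\widetilde A^*$ is Galois invariant, hence it is such a saturation, and it has negative degree by (b). Therefore $\widetilde A$ is ample by \cite[Theorem 2.4]{Har71}.

Fix distinct points $t_0,t_1\in\A^1\setminus\Sigma$. Choose a finitely generated subring $\Lambda\subseteq\C$ containing $1/m$ over which $U$, the components of $S$ and $D$, the maps $f$ and $\pi$, the points of $\Sigma\cup\{t_0,t_1\}$ and the bundles above are defined. After localising $\Lambda$, their smoothness, transversality and disjointness properties, the splitting of $E_f$, the nonvanishing of the $\lambda_z$ on $A$ and the ampleness of $\widetilde A$ hold on every fibre. Fix a closed point of $\operatorname{Spec}\Lambda$, with finite residue field $\mathbb F$. From now on, $q$ is a large power of $\#\mathbb F$ with $q\equiv1\pmod m$.

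\medskip

\emph{Step 3.}
We claim that there are a constant $\kappa\in\Z_{>0}$, independent of $q$, and integers $a(z,c)\geq0$, for $z\in\Sigma_i$ and $c\in\Supp\nu_i$, such that
\begin{equation}\label{split}
\sum_cc\,a(z,c)=q,\quad\sum_{z\in\Sigma_i}c\,a(z,c)=q\,\nu_i(c)\,\#\Sigma_i,\quad a\big(z,c(z)\big)\geq\frac q{c(z)}-\kappa.
\end{equation}

Fix $i$. By the assumption on the support of $\nu_i$, there are integers $b_c\geq0$ such that $k:=\sum_ccb_c\equiv1\pmod m$. Start with $a(z,c)=b_c$, and add $(q-k)/c(z)$ to $a(z,c(z))$. This gives the first equality. By (a), the errors in the second equality are multiples of $m$. They do not depend on $q$, and their sum over $c$ is zero. If the error is positive for $c$ and negative for $c'$, pick a point $z$ with label $c$, decrease $a(z,c)$ by $m/c$ and increase $a(z,c')$ by $m/c'$. A number of such moves independent of $q$ removes all errors, which proves the claim.

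\medskip

\emph{Step 4.}
We now work over $\mathbb F$. Let $F$ denote the $q$-th power Frobenius endomorphism, and set $g:=f\circ F$. Let $Z^0_{i,c}:=\sum_{z\in\Sigma_i}a(z,c)z$, so that $g^*D_i=\sum_ccZ^0_{i,c}$.

Let $E'\subseteq F^*E_f=g^*T_U({-}\log S)$ be the sheaf of sections $\xi$ such that $\xi(x)/x$ has a pole of order at most $a(z,c(z))$ at each $z\in\Sigma$. Equivalently, $\xi(x)$ vanishes to order at least $q-a(z,c(z))$, and this number is at most $qw(z)+\kappa$ by \eqref{split}. Hence, for $A':=E'\cap F^*A$, we have an inclusion of bundles of the same rank
$$F^*\widetilde A\otimes\pi^*\OO({-}\kappa\Sigma)\subseteq\pi^*A'.$$
The left-hand side is the pullback under $F$ of the $\Q$-twist of $\widetilde A$ by ${-}\frac\kappa q\pi^*\Sigma$, so it is ample for $q\gg0$. Fix such a $q$. Then $A'$ is ample. Since the $\lambda_z$ are nonzero on $A$, we have $E'/A'\simeq\OO^{\oplus b}$. Consequently,
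\begin{equation}\label{van}
H^1\big(E'({-}t_0)\big)=0,\quad\text{and}\quad H^1\big(E'({-}t_0-t_1)\big)=0\ \text{ if }b=0.
\end{equation}
The same vanishing holds for $g^*T_U$, which contains $E'$.

\medskip

\emph{Step 5.}
Let $H$ be the $\Lambda$-scheme which parametrises morphisms $u\colon\PP^1\to U$, with image not contained in $S+D$ and with $u(\infty)\notin D$, together with effective divisors $Z_{i,c}$ on $\PP^1$ of degree $\deg Z_{i,c}^0$, such that
$$u^*S_j=(S_j\cdot g)\,\infty\quad\text{and}\quad u^*D_i=\sum\nolimits_ccZ_{i,c}$$
for all components $S_j$ of $S$ and all $i$. It is the fibre product, over $\prod_j\Div\times\prod_i\Div$, of an open subset of $\Mor(\PP^1,U)$ and of the space of the divisors $Z_{i,c}$. All three spaces are smooth over $\Lambda$ at the points given by $(g,Z^0_{i,c})$.

Each $c$ is invertible in $\mathbb F$. Hence first order deformations of the $Z^0_{i,c}$ produce all polar parts of order at most $a(z,c(z))$ at the points $z\in\Sigma$. By \eqref{seq}, the quotient of the tangent space of $\prod_j\Div\times\prod_i\Div$ by these polar parts is $H^0(g^*T_U/E')$. By \eqref{van}, the map
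$$H^0(g^*T_U)\to H^0(g^*T_U/E')\oplus T_{U,g(t_0)}$$
is surjective. Thus the fibre product is transversal at $(g,Z^0_{i,c})$, and the evaluation $H\to U$ at $t_0$ is smooth there. If $b=0$, the same holds for the evaluation $H\to U\times_\Lambda U$ at $(t_0,t_1)$.

Replace $H$ by a neighbourhood of this point on which these properties hold. It is smooth over $\Lambda$, so its generic fibre is nonempty. Let $M$ be an irreducible component of $H\times_\Lambda\C$. It gives a covering family, which joins two general points if $b=0$, and for $u\in M$ we have
\begin{equation}\label{dim}
\dim M=\chi\big(u^*T_U({-}\log(S+D))\big)+\sum\nolimits_{i,c}\deg Z_{i,c}.
\end{equation}

\medskip

\emph{Step 6.}
It remains to compute the profiles of a general $u\in M$. Let $E''\subseteq u^*T_U({-}\log S)$ be the sheaf of sections $\xi$ such that $\xi(x)/x$ has at most simple poles. The multiplicities of $u^*D$ are constant near $u$ in $M$, so the tangent space of $M$ maps into $H^0(E'')$. This map is injective, because $M\to\Mor(\PP^1,U)$ is quasi-finite and we are in characteristic zero. As the family is covering, $E''$ is generically generated by global sections, so $H^1(E'')=0$. Hence
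$$\dim M\leq\chi(E'')=\chi\big(u^*T_U({-}\log(S+D))\big)+\#u^{-1}(D).$$
Comparing with \eqref{dim}, we see that the divisor $\sum_{i,c}Z_{i,c}$ is reduced. Therefore $u^*D_i$ has exactly $\deg Z_{i,c}$ points of multiplicity $c$, and $u$ has profile $\nu_i$ along $D_i$ by \eqref{split}.
\end{proof}

\section{The geometric form of Nonvanishing}\label{sec:nonvan}

In this section we prove the results stated in the introduction. We first remove the condition on greatest common divisors, by means of a standard Seifert bundle construction.

\begin{lemma}\label{seifert}
Let $(X,\Delta)$ be a projective $\Q$-factorial dlt pair, and write $\Delta=\lfloor\Delta\rfloor+\sum\delta(\nu_i)D_i$ with all $\delta(\nu_i)>0$. Let $g_i$ be the greatest common divisor of $\Supp\nu_i$, and define profiles by $\nu_i'(c):=\nu_i(g_ic)$. Then there are a projective dlt pair $(X',\Delta')$, an equidimensional surjective morphism $\pi\colon X'\to X$ and a reduced $\pi$-ample divisor $S'$ such that:
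\begin{enumerate}[\normalfont(i)]
\item $\pi^*D_i=g_iD_i'$, where $D_i'$ is reduced and contains no log canonical centre,
\item $\Delta'=S'+\pi^*\lfloor\Delta\rfloor+\sum\delta(\nu_i')D_i'$ and $K_{X'}+\Delta'\sim_\Q\pi^*(K_X+\Delta)$,
\item the preimage of a large open subset is large,
\item $\pi$ contracts no nonconstant morphism $\A^1\to X'\setminus S'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\ell>0$, divisible by all $g_i$, such that $L:=\sum\frac\ell{g_i}D_i$ is Cartier. Let $p\colon P\to X$ be the projectivisation of $\OO_X\oplus\OO_X(L)$, with its two disjoint sections $P_0$ and $P_\infty$. They can be labelled so that $P_0-P_\infty+p^*L$ is the divisor of a rational function $\phi$. Let $X'$ be the normalisation of $P$ in $\C(P)(\phi^{1/\ell})$, and let $S'$ be the reduced preimage of $P_0+P_\infty$.

The finite map $X'\to P$ has ramification index $\ell$ over $P_0+P_\infty$ and $g_i$ over $p^*D_i$, and it is unramified over all other divisors. Since $1-\delta(\nu_i')=g_i(1-\delta(\nu_i))$, the pair $(X',\Delta')$ is the crepant pullback of $(P,P_0+P_\infty+p^*\Delta)$. So it is log canonical, and each of its log canonical centres maps onto $X$ or onto a log canonical centre of $(X,\Delta)$. Over $X\setminus\bigcup D_i$ it is the product of $(X,\Delta)$ with $(\PP^1,0+\infty)$. Hence it is dlt, and (i)--(iii) hold. Finally, (iv) holds because the fibres of $P\setminus(P_0\cup P_\infty)\to X$ are isomorphic to $\C^*$.
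\end{proof}

\begin{prop}\label{dlt}
Let $(X,\Delta)$ be a projective dlt pair, and write $\Delta=\lfloor\Delta\rfloor+\sum\delta(\nu_i)D_i$ with all $\delta(\nu_i)>0$. Assume that $K_X+\Delta$ is not pseudoeffective, and let $U$ be a smooth large open subset. Then there is a covering family of curves $f\colon\PP^1\to U$ with $f^{-1}(\lfloor\Delta\rfloor)\subseteq\{\infty\}$ and $f(\infty)\notin\bigcup D_i$, which have profile $\nu_i$ along $D_i$ for every $i$.
\end{prop}

\begin{proof}
We are free to replace $U$ by a smaller large open subset, and to pass to small $\Q$-factorializations.

\medskip

\emph{Step 1.}
Apply Lemma \ref{seifert}, and choose a smooth large open subset of $\pi^{-1}(U)$ on which the components of $\sum D_i'$ are disjoint. A covering family in this subset, with profile $\nu_i'$ along each component of $D_i'$ and with the other required properties, projects to the required family on $X$. Hence we may assume that $X$ is $\Q$-factorial and that each $\Supp\nu_i$ has greatest common divisor $1$. Some defects may now be zero, but no $D_i$ contains a log canonical centre.

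\medskip

\emph{Step 2.}
For a small rational $\varepsilon>0$, set $\Delta^+:=\Delta+\varepsilon\sum D_i$. Then $(X,\Delta^+)$ is dlt with the same log canonical centres, and $K_X+\Delta^+$ is not pseudoeffective. By \cite[Corollary 1.3.3]{BCHM} and the usual perturbation to a klt pair, a $(K_X+\Delta^+)$-MMP with scaling of an ample divisor ends with a Mori fibre space $X_1\to T$.

The map $X_1\dashrightarrow X$ is an isomorphism at all points of codimension $1$. It is also an isomorphism at the generic points of the log canonical centres on $X_1$, since discrepancies increase strictly over the loci modified by the MMP \cite[Lemma 3.38]{KM98}. So it embeds a large open subset of $X_1$ into $U$. Curves in this subset do not meet the contracted divisors. We may therefore assume that there is a $(K_X+\Delta^+)$-Mori fibre space $g\colon X\to T$.

\medskip

\emph{Step 3.}
Choose an ample divisor $H$ on $T$ such that $g^*H-(K_X+\Delta^+)$ is ample. Add to $\Delta^+$ a general effective $\Q$-divisor with small coefficients in this $\Q$-linear equivalence class. We obtain a dlt pair $(X,\Gamma)$ with
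$$\Gamma\geq\Delta^+,\qquad S:=\lfloor\Gamma\rfloor=\lfloor\Delta\rfloor,\qquad K_X+\Gamma\sim_\Q g^*H.$$
Shrink $U$ so that it is as in Setup \ref{setup} and remains large. Effective divisors are nef over $T$, so $g$ is also a $(K_X+S)$-Mori fibre space. By Lemma \ref{mfs}, the set $U$ contains a log free curve contracted by $g$, and $K_X+\Gamma$ has degree zero on it. Proposition \ref{ram} now gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
One implication in (i) is Lemma \ref{easy}. Assume that $K_X+\Delta$ is not pseudoeffective.

Let $\pi\colon Y\to X$ be a log resolution which is an isomorphism over $X^\circ$ and such that $E:=\pi^{-1}(X\setminus X^\circ)_{\rm red}$ is a divisor. Set $\Delta_Y:=\pi_*^{-1}\Delta+E$. Then $K_Y+\Delta_Y$ is not pseudoeffective, since its pushforward is not. In the situation of (ii), apply Proposition \ref{dlt} to $(Y,\Delta_Y)$. The restrictions of the resulting curves to $\A^1$ avoid $\lfloor\Delta_Y\rfloor$, so they lie in $X^\circ\setminus\lfloor\Delta\rfloor$. This proves (ii).

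For (i), first increase the coefficients of $\Delta_Y-\lfloor\Delta_Y\rfloor$ slightly, to rational numbers less than $1$, keeping the log canonical divisor outside the pseudoeffective cone. Choose profiles with these defects and argue as before. The curves obtained are $\Delta$-ramified.

For (iii), use the same argument with a small $\Q$-factorialization in place of $Y$, and take $U=X^\circ$ in Proposition \ref{dlt}. This set is large because a klt pair has no log canonical centres.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{easy}, (a) and (b) exclude each other. If (b) fails, then $K_X+\Delta$ is pseudoeffective by Theorem \ref{main2}, and (a) holds by \cite[Theorem 1.1]{LM}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{all}]
By \cite{Ope26}, every smooth complex projective variety with pseudoeffective canonical class has a nonzero pluricanonical form. By \cite[Theorem 1.4]{Has18}, this implies the Nonvanishing conjecture for all projective log canonical pairs. Now apply Theorem \ref{main2}(i).
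\end{proof}

\section{Around log Fano pairs and pseudoeffective thresholds}

For profiles supported at one integer, the following result is Campana's conjecture on the rational connectedness of Fano orbifolds, for which see \cite{CT26b}.

\begin{thm}\label{fano}
Let $(X,\Delta)$ be a projective klt pair of positive dimension such that ${-}(K_X+\Delta)$ is ample, and write $\Delta=\sum\delta(\nu_i)D_i$ for profiles $\nu_i$ of positive defect. Then two general points of $X$ are joined by a curve $\PP^1\to X^\circ$ which has profile $\nu_i$ along $D_i$ for every $i$.
\end{thm}

\begin{proof}
Pass to a small $\Q$-factorialization, on which ${-}(K_X+\Delta)$ is nef and big. There is a $\Q$-divisor $\Theta\geq0$, whose support contains all $D_i$, such that $(X,\Delta+\Theta)$ is klt and ${-}(K_X+\Delta+\Theta)$ is ample. In the notation of Lemma \ref{seifert}, the pair $(X',\Delta'-\eta S'+\pi^*\Theta)$ is a klt log Fano pair for small rational $\eta>0$. Adding a general ample $\Q$-divisor gives a klt pair $(X',\Gamma)$ with $K_{X'}+\Gamma\sim_\Q0$, whose coefficients along $D_i'$ exceed $\delta(\nu'_i)$.

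By \cite[Corollary 1.3.2]{BCHM}, a small $\Q$-factorialization of $X'$ has an anticanonical model. This model is a klt Fano variety, and the map to it is a birational contraction. By Theorem \ref{Xu} and \cite[Proposition II.3.7]{Kol96}, every smooth open subset of $X'$ whose complement has codimension at least $2$ therefore contains a very free rational curve. Apply the last part of Proposition \ref{ram} to a suitable such subset of $\pi^{-1}(X^\circ)$, with $S=0$ and the profiles $\nu_i'$, and project the curves to $X$.
\end{proof}

Pseudoeffective thresholds are the starting point of the argument in \cite{LM}. They can be computed by counting points on rational curves.

\begin{coro}
Let $X$ be a smooth projective uniruled variety and $D$ a smooth prime divisor such that $K_X+D$ is pseudoeffective. Let $\tau$ be the smallest real number such that $K_X+\tau D$ is pseudoeffective. Then
$$1-\tau=\inf_f\frac{\#f^{-1}(D)}{D\cdot f},$$
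where $f$ runs over the general members of covering families of rational curves. The infimum is not attained.
\end{coro}

\begin{proof}
Every such $f$ has $K_X\cdot f<0$, so $D\cdot f>0$ and $0<\tau\leq1$. By \eqref{count} we have $(1-\tau)D\cdot f\leq(K_X+D)\cdot f\leq\#f^{-1}(D)-2$. For the opposite inequality, apply Theorem \ref{main2}(iii) to $(X,\delta D)$ for $0<\delta<\tau$.
\end{proof}

We end with the example announced in the introduction.

\begin{exam}\label{example}
Let $D\subseteq\PP^2$ be a smooth curve of degree $7$ and let $\Delta=\frac25D$, so that ${-}(K_{\PP^2}+\Delta)$ is ample. Let $f$ be a general member, of degree $d$, of a covering family of rational curves. By \eqref{count} we have $\#f^{-1}(D)\geq4d+2$. So $f$ meets $D$ transversally in at least $2(4d+2)-7d\geq5$ points.

A boundary on $\PP^1$ which makes $f$ an orbifold morphism to $(\PP^2,\Delta)$, in the sense of \cite[\S2]{Cam16}, has coefficient at least $\frac25$ at each of these points. Its degree is therefore at least $2$, and the orbifold curve is not rational. On the other hand, by Theorem \ref{fano} two general points are joined by a rational curve for which exactly one fifth of the intersection with $D$ is transversal and the remaining four fifths consist of simple tangencies.
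\end{exam}

\end{document}
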